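\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[An optimal Apollonian packing in nine dimensions]{Hyperbolic volume and the optimality of an Apollonian packing in nine dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spheres of a Kleinian sphere packing in $\R^n$ bound a convex region of $\HH^{n+1}$. The volume of this region per unit of boundary area measures how efficient the packing is. Miyamoto's simplex bound shows that the ratio is least for the Apollonian circle packing when $n=2$ and for the Soddy packing when $n=3$, but that bound is not attained for any larger $n$. In this paper, we find the minimum for $n=9$. It is $128\pi^5/(31185\,\zeta(5))$, and the only packing that attains it is the Apollonian packing of Maxwell and Baragar that is built on the $E_8$ lattice. This gives the sharp lower bound for the volume of a hyperbolic $10$-manifold in terms of the area of its totally geodesic boundary, and the densest periodic packing of $\HH^{10}$ by hyperplanes.
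\end{abstract}

\maketitle

\section*{Introduction}

Baragar \cite{Bar20} showed that there can be several Apollonian packings in one dimension, and that some are more efficient than others. He calls one packing more efficient than another if its residual set lies inside that of the other. It is natural to ask whether any of these higher dimensional packings is the best of all. To pose that question one needs a number, since two residual sets are seldom nested.

Hyperbolic geometry supplies one. The spheres of a packing $\cP$ in $\R^n$ are the boundaries of disjoint hyperplanes in $\HH^{n+1}$, and these enclose a convex region $\cK$. If $\cP$ is maximal and crystallographic, or more generally Kleinian, then $\cK$ has finite volume and finite boundary area modulo its symmetries. Let $\rho(\cP)$ be the ratio of the first to the second. It does not depend on the perspective, and it is proportional to the mean distance that a geodesic travels in $\cK$ before it leaves through one of the hyperplanes. The smaller it is, the sooner the spheres capture the space.

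Miyamoto \cite{Miy94} bounded $\rho(\cP)$ from below by the corresponding ratio for the truncated simplex spanned by $n+2$ mutually tangent spheres. This is the analog for hyperplanes of the simplex bounds of Rogers \cite{Rog58} and B\"or\"oczky \cite{Bor78} for balls. Other bounds of this kind are in \cite{BK10,BB20}. Miyamoto's simplex has dihedral angle $\arccos\frac1{n-1}$, so it tiles only for $n=2$ and $3$, where it gives the Apollonian and Soddy packings. We know of no published determination of the least value of $\rho$ for any $n\geq4$.

In this paper, we settle the case $n=9$. Let $\cP_9$ be the packing with Coxeter graph $T_{238}$. It appears in Maxwell's tables \cite{Max82}, and Baragar \cite[Section 5]{Bar20} showed that it is Apollonian and grows out of a layer of equal spheres centered on the $E_8$ lattice. We prove (Theorem \ref{main}) that
\[
\rho(\cP)\geq\rho(\cP_9)=\frac{128\,\pi^5}{31185\,\zeta(5)}=1.21133\ldots
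\]
for every Kleinian packing $\cP$ in $\R^9$, with equality only for $\cP_9$. The competitors need not be Apollonian, arithmetic, or generated by reflections. Another measure of efficiency is the Hausdorff dimension of the residual set, and we do not prove that $\cP_9$ minimizes that.

The difficulty is that $\cP_9$ has two kinds of holes, simplices and cross-polytopes, and the simplices are better than the average. We must show that no packing can profit from having more of them. We cut the Voronoi cells into pieces indexed by flags, as Rogers did. We borrow two more ideas from the work of Marchal \cite{Mar11} and Hales \cite{Hal12} on the Kepler problem: we truncate at the depth of the cross-polytope, and we let cells that share a face of codimension two exchange payments. The main new tool is a random flag with explicit transition probabilities. It shows that a simplex with a given excess costs at least a fixed function of that excess, however the excess is spread over its edges. This leaves a problem about plane polygons. We do not use Viazovska's theorem \cite{Via17}, and the numerical steps need only a hand calculator.

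The paper is organized as follows. Section \ref{s1} contains the definitions and the value of $\rho(\cP_9)$. In Section \ref{s2} we state the theorem and reduce it to a sum over flags. In Section \ref{s3} we estimate a single flag, in Section \ref{s4} the flags of a simplex, and in Section \ref{s5} the flags of a polygon. Section \ref{s6} finishes the proof.

\section{Background}\label{s1}

\subsection{Sphere packings in Lorentz space}
We use the conventions of \cite{Bar20}. The product on $\R^{1,10}$ has signature $(1,10)$, and $\HH^{10}$ is one sheet of $\x\cdot\x=1$. A {\it sphere} is a vector $s$ with $s\cdot s=-1$, and $H_s$ is the hyperplane $\x\cdot s=0$. A {\it packing} is a nonempty set $\cP$ of spheres such that $s\cdot s'\geq1$ for $s\neq s'$ and
\[
\cK=\{\x\in\HH^{10}:\x\cdot s\geq0\text{ for all }s\in\cP\}
\]
has interior points. Two spheres are tangent when $s\cdot s'=1$. The distance $d$ from $\x\in\cK$ to $H_s$ satisfies $\sinh d=\x\cdot s$.

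We call $\cP$ {\it cofinite} if it is preserved by a discrete group $\Gamma$ of isometries for which both terms of
\[
\rho(\cP)=\frac{\vol(\cK/\Gamma)}{\area(\partial\cK/\Gamma)}
\]
are finite. Any such $\Gamma$ has finite index in the full symmetry group, so the ratio depends only on $\cP$. The maximal crystallographic packings of \cite{Bar20} and the Kleinian packings of \cite{KK23} are cofinite. Indeed, for these $\cK/\Gamma$ is the convex core of a geometrically finite group, and a uniform neighborhood of such a core has finite volume \cite{Bow93}.

\subsection{The packing in nine dimensions}\label{s1.2}
The graph $T_{238}$ is a chain $\alpha_1,\dots,\alpha_{10}$ with one more node $\alpha_0$ joined to $\alpha_8$. We take $\alpha_i\cdot\alpha_i=-1$, so joined nodes have product $1/2$. Let $W$ be the Weyl group, and define $s_1$ by $s_1\cdot\alpha_1=1$ and $s_1\cdot\alpha_i=0$ for $i\neq1$. Then $s_1\cdot s_1=-1$ and $\cP_9=W(s_1)$. The spheres $s_1,\dots,s_{11}$ given by $s_{i+1}=s_i+2\alpha_i$ are mutually tangent. The sphere $s'=s_9+2\alpha_0$ is tangent to $s_1,\dots,s_9$, and $s'\cdot s_{10}=s'\cdot s_{11}=3$. A fundamental domain for $W$ in $\cK$ is the Coxeter polytope of finite volume
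\begin{equation}\label{chamber}
\cF:\qquad 0\leq\x\cdot s_1\leq\x\cdot s_2\leq\dots\leq\x\cdot s_{11},\qquad \x\cdot s_9\leq\x\cdot s'.
\end{equation}

Write $w=696729600$ for the order of the Weyl group of $E_8$. The face of $\cF$ on $H_{s_1}$ is the Coxeter simplex $T_{237}$, whose volume is $\zeta(5)/(32w)$ \cite{JKRT99}. By the Gauss--Bonnet theorem, $\vol\cF=32\pi^5|\chi|/945$, where $\chi=\sum(-1)^{|T|}/|W_T|$ is summed over the sets $T$ of faces of $\cF$ whose reflections generate a finite group $W_T$. The sets that contain $H_{s_1}$ contribute $0$, since $T_{237}$ has Euler characteristic $0$. Grouping the others by the connected component of $\alpha_1$ in $T$, we get
\[
6w\chi=1-60+672-3024+6912-8640+5760-1728+\frac{1152}{11}+\frac94=-\frac1{44}.
\]
Hence $\rho(\cP_9)=128\pi^5/(31185\,\zeta(5))$. From now on, $\rho$ denotes this number.

\section{The main theorem and the Voronoi decomposition}\label{s2}

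\begin{theorem}\label{main}
Every cofinite sphere packing $\cP$ in nine dimensions satisfies
\[
\rho(\cP)\geq\frac{128\,\pi^5}{31185\,\zeta(5)}.
\]
Equality holds if and only if $\cP$ is the image of $\cP_9$ under an isometry of $\HH^{10}$.
\end{theorem}

The proof occupies the rest of the paper.

\subsection{Walls}
Assign each point of $\cK$ to its nearest hyperplane. This gives a locally finite decomposition into convex cells, whose common nine-dimensional faces we call {\it walls}. Since the volume is finite, almost every ray normal to a hyperplane reaches a wall. If it does so at distance $d$ and $t=\sinh d$, then the volume swept out per unit of area is
\[
V=\int_0^d\cosh^9x\,dx=t+\tfrac43t^3+\tfrac65t^5+\tfrac47t^7+\tfrac19t^9.
\]

Let $\cW$ be the wall between spheres $s_1$ and $s_2$. We rescale its points so that $\x\cdot s_1=\x\cdot s_2=1/\sqrt2$, which places $\cW$ in an affine space of dimension nine. Set
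\[
Y=\x\cdot\x-\tfrac12,\qquad Z=1+Y,\qquad\text{so that}\quad t=(1+2Y)^{-1/2}.
\]
The component of $\x$ perpendicular to $s_1$ has square $Z$, so projection to $H_{s_1}$ has Jacobian proportional to $Z^{-5}$. Thus $\vol(\cK/\Gamma)-\rho\area(\partial\cK/\Gamma)$ is a sum, over the orbits of such ordered pairs $(s_1,s_2)$, of positive multiples of
\begin{equation}\label{wall}
\int_{\cW}\psi(Y)\,d\x,\qquad\text{where}\quad\psi(Y)=Z^{-5}(V-\rho).
\end{equation}
Here and below, sums and integrals on a wall are taken modulo the stabilizer of $(s_1,s_2)$, and each object is counted with the reciprocal of the order of its own stabilizer. They converge absolutely because $\cP$ is cofinite.

We will show that \eqref{wall} is never negative. As $\psi>0$ for $Y\leq0$, we may assume that $Y>0$ somewhere on $\cW$, and we may discard all but the part $\cW_\emptyset$ where $Y\geq0$.

\subsection{Faces}
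For a finite set $\tau$ of spheres other than $s_1$ and $s_2$, let $G_\tau$ be the matrix with entries $(1-s\cdot s')/2$, for $s,s'\in\tau\cup\{s_1,s_2\}$. Its diagonal entries are $1$ and its other entries are at most $0$. We call $\tau$ {\it admissible} if $G_\tau$ is positive definite. In that case $G_\tau^{-1}=\sum_k(I-G_\tau)^k$ is entrywise at least $I$, so
\[
N_\tau=\one^TG_\tau^{-1}\one-2\geq|\tau|.
\]
We call $N_\tau-|\tau|$ the {\it excess} of $\tau$. It vanishes exactly when all the spheres involved are mutually tangent. Let $\cW_\tau$ be the subset of $\cW_\emptyset$ where $\x\cdot s=1/\sqrt2$ for all $s\in\tau$.

\begin{lemma}\label{faces}
The face $\cW_\tau$ contains a point with $Y>0$ if and only if $\tau$ is admissible. If so, and if $N_\tau>0$, then it spans a Euclidean space of dimension $9-|\tau|$, on which
\[
Y=1/N_\tau-|\x-o_\tau|^2.
\]
The center $o_\tau$ lies in the relative interior of $\cW_\tau$.
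\end{lemma}

\begin{proof}
Suppose $\x\in\cW_\tau$ has $t<1$. Projecting the spheres perpendicularly to $\x$ shows that $2G_\tau-(1-t^2)\one\one^T$ is positive semidefinite. So $G_\tau$ is too, and its kernel is perpendicular to $\one$. By the signs of the entries of $G_\tau$, taking absolute values of coordinates preserves this kernel. Hence the kernel is zero.

Conversely, let $\tau$ be admissible with $N_\tau>0$. The Gram matrix $\one\one^T-2G_\tau$ is then nonsingular with one positive eigenvalue. Let $o_\tau$ be the combination of the spheres with the positive coefficients $G_\tau^{-1}\one/(\sqrt2N_\tau)$. Its product with each of these spheres is $1/\sqrt2$, and $Y(o_\tau)=1/N_\tau$. Its product with any other sphere of $\cP$ is at least $(N_\tau+2)/(\sqrt2N_\tau)>1/\sqrt2$. The lemma follows.
\end{proof}

Put $\nu=N_\emptyset$, which is $0$ exactly when $s_1$ and $s_2$ are tangent, and $\mu_\tau=N_\tau-\nu$. Eliminating $s_1$ and $s_2$ from the system $G_\tau v=\one$ leaves a system $G'v=\eta$, where $\eta_i\geq1$ and $G'\leq I$ entrywise. Define
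\[
B_{ij}=\delta_{ij}-G'_{ij}/(\eta_i\eta_j)\geq0.
\]
This number depends on $i$ and $j$ but not on $\tau$. Let $B_\tau=[B_{ij}]_{i,j\in\tau}$, and set
\[
z^\tau=(I-B_\tau)^{-1}\one=\sum_{k\geq0}B_\tau^k\one,\qquad \ell_\tau=\sqrt{\det(I-B_\tau)}.
\]
Then $z_i^\tau\geq1$ and $\mu_\tau=\sum_iz_i^\tau$. By Schur complements and the series above,
\begin{equation}\label{step}
1\leq N_\tau-N_{\tau\setminus i}=\bigl(z_i^\tau\ell_\tau/\ell_{\tau\setminus i}\bigr)^2\leq(z_i^\tau)^2.
\end{equation}

\subsection{Flags}
Let $\Psi(Y)=\int_Y^\infty\psi$.

\begin{lemma}\label{cone}
There are constants $C>0$ and $C'\geq0$ such that
\[
C\int_{\cW_\emptyset}\psi\;\geq\;C'\,\Psi(0)+\sum_{|\tau|=1}\sqrt{1-\nu/N_\tau}\int_{\cW_\tau}\Psi,
\]
where the sum is over admissible sets. Equality holds if $\nu=0$. The first term on the right comes from the part of the boundary of $\cW_\emptyset$ on $Y=0$.
\end{lemma}

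\begin{proof}
If $\nu=0$, then $\cW_\emptyset$ is a union of half-lines in the null direction $s_1+s_2$, along which $Y$ grows at a constant rate. Each starts on a face or on $Y=0$, and we integrate along them.

If $\nu>0$, we cut $\cW_\emptyset$ into cones with apex $o_\emptyset$. The cone over $\cW_\tau$ has height $\nu^{-1/2}\sqrt{1-\nu/N_\tau}$. Write $\psi=Z^{-11/2}h(Z)$. The function $h=(V-\rho)/(\sqrt2\tanh d)$ decreases in $Z$, because $V$ is a convex function of $\tanh d$ that vanishes at $0$. Put $Z_0=1+1/\nu$. The radial integral toward a boundary point with parameter $Z$ is
\[
\int_Z^{Z_0}\frac{(Z_0-w)^{7/2}h(w)}{2(Z_0-Z)^{9/2}w^{11/2}}\,dw=\frac{Z^{-9/2}}{2Z_0}\int_0^1\theta^{7/2}h(w)\,d\theta,\qquad \frac1w=\frac{1-\theta}{Z_0}+\frac\theta Z.
\]
Since $w\leq Z/\theta$, we may replace $h(w)$ by $h(Z/\theta)$ to get the lower bound $\Psi(Y)/(2Z_0)$.
\end{proof}

We now cut each $\cW_\tau$ into cones with apex $o_\tau$, one over each of its facets and one over its boundary on $Y=0$, and we repeat this in the facets. The resulting pieces are indexed by {\it flags}, that is, by chains $\tau_1\subset\dots\subset\tau_k$ of admissible sets with $|\tau_m|=m$. A flag of length $9$ ends at a vertex, and a shorter flag ends on $Y=0$. When $k=8$, we count one flag for each end of the segment $\cW_{\tau_8}$ that lies on $Y=0$. We regard the term $C'\Psi(0)$ as a flag of length $0$, and we ignore pieces of volume zero. Write $N_m=N_{\tau_m}$ and $y_m=1/N_m\leq1/m$, with $N_0=\nu$ and $N_m=\infty$ for $m>k$.

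The {\it weight} $\omega$ of a flag is the volume of its piece times $\sqrt{1-\nu y_1}$. The successive cones have heights $\sqrt{y_{m-1}-y_m}$, so for $k=9$, and in the limit for $k=8$,
\begin{equation}\label{weight}
\omega=\frac{\sqrt{N_9}}{8!}\prod_{m=1}^9\frac{\sqrt{N_m-N_{m-1}}}{N_m}.
\end{equation}
At a uniformly random point of the piece, $Y$ is distributed as $Y_1$, where
\begin{equation}\label{law}
Y_9=y_9,\qquad Y_m=(1-\theta_m)y_m+\theta_mY_{m+1},
\end{equation}
and the $\theta_m\in[0,1]$ are independent with densities proportional to $\theta^{(9-m)/2-1}$. The {\it value} of the flag is $g=\EE\,\Psi(Y_1)$. It remains to show that $\sum\omega g\geq0$.

Two values are special. Both have $y_m=1/m$ for $m\leq8$. The value $g_S$ of the simplex has $y_9=1/9$, and the value $g_C$ of the cross-polytope has $y_9=0$. They satisfy
\begin{equation}\label{balance}
g_S+6g_C=0.
\end{equation}
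To see this, consider the polytope \eqref{chamber}, which lies between $H_{s_1}$ and the wall of $(s_1,s_2)$. Its face equidistant from $s_1,s_2,s_3$ is the iterated cone, from the centers of $\{s_3\},\dots,\{s_3,\dots,s_8\}$, over half of the face of $\{s_3,\dots,s_9\}$. That face is the isosceles triangle cut out by $s_{10}$, $s_{11}$ and $s'$, with $Y=1/9$ at its apex and $Y=0$ at its other vertices. So $\cF$ accounts for one flag of value $g_S$ and two of value $g_C$. By \eqref{weight}, each of the latter has three times the weight of the former. Now \eqref{balance} follows from the definition of $\rho$ and the equality in Lemma \ref{cone}.

\section{The value of a flag}\label{s3}

\begin{lemma}\label{psi}
On $[0,1]$, the function $\psi$ is convex, and $\psi(Y')\geq\psi(Y)-0.00012$ for $Y'\leq Y$. The function $\psi_1=\psi+0.012$ is positive there, and $-\psi_1'\leq10.5\,\psi_1$.
\end{lemma}

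\begin{proof}
Let $h=-Z\,dV/dZ=t(1+t^2)^5/2$. Then
\[
Z^6\psi'=-5(V-\rho)-h,\qquad Z^7\psi''=30(V-\rho)+(11.5+5.5t^2)h.
\]
The last expression increases with $t$ and exceeds $7.5$ at $t^2=1/3$, so $\psi''>0.058$. Since $\psi'(1)<0.0035$, the positive part of $\psi'$ has integral at most $0.0035^2/0.116<0.00012$. Positivity of $\psi_1$ follows, as $\psi(1)>-0.009$.

The last claim says that $R(t)-\rho(10.5Z-5)+0.126Z^6\geq0$, where
\[
R(t)=\tfrac{21}{4}t^{-1}+\tfrac{27}4t+\tfrac{62}{15}t^3-\tfrac{17}{10}t^5-\tfrac{359}{84}t^7-\tfrac{89}{36}t^9-\tfrac12t^{11}.
\]
For $Z\leq1.45$ we drop the term $0.126Z^6$. What is left is concave in $t$, and exceeds $0.52$ and $0.37$ at the two ends. For $1.45\leq Z\leq2$ we have $R'(t)<0$, so $R>12.76$. The minimum of $12.76-\rho(10.5Z-5)+0.126Z^6$ exceeds $0.17$.
\end{proof}

\begin{theorem}\label{slopes}
We have $g_C>g_S$. Let $f=g/(g_C-g_S)$ and $X_m=1-my_m\in[0,1]$. Then every flag satisfies
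\[
f\geq-\tfrac67+\gamma(X_9)+\sum_{m=1}^8\kappa_mX_m,\qquad\gamma(X)=X-0.11X(1-X),
\]
where $(\kappa_1,\dots,\kappa_8)=(9.4,\ 8,\ 8,\ 8,\ 6.3,\ 4.7,\ 3.25,\ 1.98)$.
\end{theorem}

\begin{proof}
Suppose $\theta\in[0,1]$ has density proportional to $\theta^{k-1}v(\theta)$, with $(\log v)'\leq b$ and $b\geq0$. Integrating the derivatives of $\theta^k(1-\theta)v$ and $\theta^k(1-\theta)^2v$ gives
\[
\EE\,\theta\leq k\,\EE(1-\theta)+b\,\EE\,\theta(1-\theta),\qquad 2\,\EE\,\theta(1-\theta)\leq(k+b)\,\EE(1-\theta)^2.
\]
Hence
\begin{equation}\label{tilt}
\frac{\EE\,\theta}{\EE(1-\theta)}\leq Q(k,b)=k+\frac{b(k+b)}{k+b+2}.
\end{equation}

By \eqref{law}, $Y_1=\sum w_my_m$, where $w_m=\theta_1\cdots\theta_{m-1}(1-\theta_m)$ for $m\leq8$ and $w_9=\theta_1\cdots\theta_8$. We have $\EE\,w_m=(10-m)/45$. Let $Y_m^0$ be the variables \eqref{law} for $y_m=1/m$, and let $E_m=\EE\,w_m\psi_1(Y_1^0)$. Define
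\[
\psi_{m+1}(y)=\EE\,\theta_m\psi_m\bigl((1-\theta_m)/m+\theta_my\bigr),\qquad0\leq y\leq1/(m+1).
\]
If $-\psi_m'\leq L_m\psi_m$, then \eqref{tilt} shows that $-\psi_{m+1}'\leq L_{m+1}\psi_{m+1}$ with
\[
L_{m+1}=\frac{L_mQ}{1+Q},\qquad Q=Q\Bigl(\frac{11-m}2,\frac{L_m}m\Bigr).
\]
Also $E_m=\EE(1-\theta_m)\psi_m(Y_m^0)$ and $E_{m+1}+\dots+E_9=\EE\,\theta_m\psi_m(Y_m^0)$. Conditioning on $Y_{m+1}^0\geq1/9$ and using \eqref{tilt} again, we get
\[
E_m\geq(E_{m+1}+\dots+E_9)\Big/Q\Bigl(\frac{9-m}2,\ L_m\Bigl(\frac1m-\frac19\Bigr)\Bigr).
\]
These two recursions give the following table, with the first row rounded up and the second rounded down.
\[
\begin{array}{c|ccccccccc}
m&1&2&3&4&5&6&7&8&9\\ \hline
L_m&10.5&9.82&8.80&7.60&6.31&5.02&3.78&2.64&1.65\\
E_m/E_9&2.06&3.33&4.01&4.22&4.05&3.564&2.846&1.969&1
\end{array}
\]

Let $\epsilon=0.012/(45E_9)$. The mean of $Y_1^0$ with respect to the density $45w_9$ is $\frac1{66}\bigl(\sum_{m\leq8}\frac{12-m}m+\frac69\bigr)=0.38304\ldots$, and $\psi>0.0958$ there. By Jensen's inequality, $\epsilon<0.112$.

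Starting from $g_S$, we first lower $y_9$ to $(1-X)/9$. This raises $g$ by
\[
\frac{E_9}9\bigl(I(X)-\epsilon X\bigr),\qquad\text{where}\quad I(X)=\frac1{E_9}\int_0^X\psi_9\Bigl(\frac{1-x}9\Bigr)dx.
\]
We have $I'(0)=1$ and $(\log I')'\leq\Lambda=1.65/9$, while $I'\geq1-0.01\epsilon$ by Lemma \ref{psi}. So $0.998<I(1)<1.0976$, and in particular $g_C>g_S$. Moreover
\[
\frac{I(X)}{I(1)}\geq\frac{\exp(\Lambda X)-1}{\exp\Lambda-1}\geq X-0.095X(1-X).
\]
As $I(1)/(I(1)-\epsilon)<1.13$, this step raises $f$ by at least $\gamma(X)$.

Next we lower $y_1,\dots,y_8$. Throughout, $Y_1\leq Y_1^0$, so $\psi(Y_1)\geq\psi_1(Y_1^0)-0.01212$. Thus $f$ rises by at least
\[
\sum_{m=1}^8\frac9m\cdot\frac{E_m/E_9-1.01(10-m)\epsilon}{1.0976-\epsilon}\,X_m.
\]
The coefficients decrease with $\epsilon$, and at $\epsilon=0.112$ they exceed the $\kappa_m$. Finally, the starting value of $f$ is $-6/7$, by \eqref{balance}.
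\end{proof}

If $\nu\geq1/20$, then $X_m\geq1/(20m+1)$, and the terms with $m\leq4$ already make $f>0$ for every flag. {\it We assume from now on that $\nu<1/20$.}

\section{The flags of a simplex}\label{s4}

We will define a {\it payment} $P$ for each flag. In this section we show that the flags with a common end can afford their payments. In the next we show that the payments made in each two-dimensional face have a nonnegative sum.

\subsection{Polygons}\label{s4.1}
Let $\tau$ be admissible with $|\tau|=7$, and write $N=N_\tau\geq7$. We call $\cW_\tau$ a {\it polygon}. It lies in a disk of radius $1/\sqrt N$, and is bounded by {\it sides} $\cW_{\tau\cup i}$, perhaps infinitely many, and by part of the circle. Put $p_i=N_{\tau\cup i}-N\geq1$. The side $i$ lies at distance $c_i/\sqrt N$ from the center, where $c_i^2=p_i/(N+p_i)$.

Given two sides $i$ and $j$, eliminate $s_1$, $s_2$ and $\tau$ from the system $G_{\tau\cup\{i,j\}}v=\one$. This leaves a $2\times2$ system $G'v=\eta$ with $p_i=\eta_i^2/G'_{ii}$. Let $a=-G'_{ij}/\sqrt{G'_{ii}G'_{jj}}\geq0$. The outer normals of the two sides have Gram matrix proportional to $G'+\eta\eta^T/N$, so the angle $\vartheta$ between them satisfies
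\begin{equation}\label{angle}
\cos\vartheta=c_ic_j-a\sqrt{(1-c_i^2)(1-c_j^2)}.
\end{equation}
By Lemma \ref{faces}, the sides meet inside the disk exactly when $a<1$. We then say that they form a {\it corner}, and we have
\begin{equation}\label{corner}
N_{\tau\cup\{i,j\}}=N+\frac{p_i+p_j+2a\sqrt{p_ip_j}}{1-a^2}=N+p_i+\frac{(\sqrt{p_j}+a\sqrt{p_i})^2}{1-a^2}.
\end{equation}

The center of a side cuts it into two {\it half-sides}. A flag of length $8$ or $9$ with $\tau_7=\tau$ picks out a half-side, which we describe by
\[
p=N_8-N,\qquad q=N_9-N_8,\qquad e=N_9-9.
\]
Here $q=e=\infty$ if the half-side ends on the circle. The half-side and the center of the polygon span a right triangle. Let $\alpha$ be its angle at the center, and let $S$ be its area times $112(N/7)^5$. Then
\begin{equation}\label{S}
\tan\alpha=\sqrt{\frac{qN}{pN_9}},\qquad S=56\Bigl(\frac N7\Bigr)^5\frac{\sqrt{pq}}{N_8\sqrt{NN_9}}.
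\end{equation}
At a corner, we use primes for the other half-side. By \eqref{corner},
\begin{equation}\label{partner}
p+q=p'+q',\qquad p'\leq q,\qquad p\leq q'.
\end{equation}

\subsection{Payments}
Define
\[
F(e)=\begin{cases}\dfrac67\cdot\dfrac{e-1}{e+1}&\text{if }0\leq e\leq\frac{25}{11},\\[6pt] \dfrac13&\text{if }\frac{25}{11}\leq e\leq\frac92,\\[6pt] \dfrac17+\dfrac2{3(e-1)}&\text{if }\frac92\leq e\leq\infty,\end{cases}
\qquad\quad D(p)=3.4\min\Bigl(\frac{p-1}{p+1},\frac6{11}\Bigr).
\]
Note that $D$ is constant for $p\geq3.4$. For a corner, define
\[
\Pi=133\Bigl(\frac N7\Bigr)^{9/2}\frac{a}{\sqrt{1-a^2}\,(2+e)\sqrt{9+e}}.
\]
A flag of length $8$ or $9$ pays
\begin{equation}\label{pay}
P=F(e)+(1-q^{-1/2})D(p)+\frac{\Pi}{S+S'},
\end{equation}
where the last term is omitted if the length is $8$. A flag of length $7$ pays $P=2$, and a shorter flag pays nothing. By \eqref{corner}, $a/\sqrt{(1-a^2)q}\leq1/2$. Also $N_8\leq4(2+e)$, so $\Pi/S<12.6$. Hence $6/7+P<10$ for every flag.

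The function $F$ was chosen to make the next lemma true. Let $u(e)=e/(2+e)$ and
\[
K(e)=1.98+\frac6{8+e}\Bigl(1.27+\frac5{7+e}\Bigl(1.45+\frac4{6+e}\Bigl(1.6+\frac3{5+e}\cdot1.7\Bigr)\Bigr)\Bigr).
\]

\begin{lemma}\label{budget}
For all $e\geq0$ we have $u(e)K(e)\geq D(e+1)$ and
\[
\gamma\Bigl(\frac e{9+e}\Bigr)+\frac{u(e)\,(7K(e)-3.2)}{9+e}\geq\frac67+F(e).
\]
\end{lemma}

\begin{proof}
The function $K$ is convex and decreasing. Its tangent lines at $0$, $25/11$ and $7$ give
\begin{equation}\label{lines}
7K-3.2\geq\max(29.3-5.7e,\ 26.1-2.07e,\ 20.3-0.59e).
\end{equation}
Its first three terms give
\begin{equation}\label{tail}
7K-3.2\geq10.66+26/(e-1)\qquad\text{for }e\geq7.
\end{equation}
The first claim follows from $K\geq3.4$ for $e\leq2.4$ and $K\geq1.855(1+2/e)$ for $e\geq2.4$, and these follow from \eqref{lines} and \eqref{tail}. The second claim says that
\[
7K-3.2\geq(2+e)\Bigl(\Bigl(\frac67+F\Bigr)\frac{9+e}e-1+\frac{0.99}{9+e}\Bigr).
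\]
On $[9/2,7]$ we increase $F$ to $1/3$. The right side is then convex on $[0,25/11]$ and on $[25/11,7]$. At $e=0$, $1$, $25/11$, $4$, $7$ it is less than $29.08$, $23.02$, $21.34$, $17.68$, $16.05$. So it lies below the three lines in \eqref{lines} on $[0,1]$, $[1,4]$ and $[4,7]$, respectively. For $e\geq7$ it is less than $10.66+6/e+20/(e-1)$, and we use \eqref{tail}.
\end{proof}

\subsection{A random flag}

\begin{theorem}\label{simplex}
Over the flags of length $9$ with a given last set, or the flags of length $8$ with a given end, we have $\sum\omega(f-P)\geq\nu\sum\omega$. Every shorter flag has $f>P$.
\end{theorem}

\begin{proof}
A shorter flag has $X_8=X_9=1$, so $f\geq1/7+1.98>2$.

Now fix the last set $\tau_k$, where $k=8$ or $9$. We choose the rest of the flag at random from the top down, removing $i$ from $\tau$ with probability $z_i^\tau/\mu_\tau$. Write $\mu_m=\mu_{\tau_m}$ and $x_m=1-m/\mu_m\leq X_m$. By \eqref{step} and \eqref{weight}, the weight of a flag is a constant times its probability times
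\[
J=\prod_{m=1}^k\frac{\mu_m(m+\nu)}{mN_m}=\prod_{m=1}^k\Bigl(1-\frac{\nu x_m}{m+\nu}\Bigr)^{-1}\geq1.
\]
So we must show that $\EE\,J(f-P-\nu)\geq0$.

We first remove the factor $J$. Let
\[
U=\gamma(X_9)+U',\qquad U'=8(x_1+\dots+x_4)+6.3x_5+4.7x_6+3.25x_7+1.98x_8.
\]
We have $X_1-x_1\geq(1-2x_1)\nu/(1+\nu)$. Since $\nu<1/20$, this gives $9.4X_1\geq8x_1+8.9\nu$. By Theorem \ref{slopes},
\[
f-P-\nu\geq M+3.9\nu,\qquad\text{where}\quad M=U+4\nu-\tfrac67-P.
\]
Also $1-1/J\leq\nu\sum x_m/m\leq\nu U/8$. If $M<0$, then $|M|\leq10-U$, so $|M|(1-1/J)\leq25\nu/8\leq3.9\nu$. Thus $J(M+3.9\nu)\geq M$ in all cases, and it is enough to show that $\EE\,M\geq0$.

For an admissible set $\tau$ with $m$ elements, define
\[
A(\tau)=\frac\nu2+\sum_{i\leq j\text{ in }\tau}B_{ij}.
\]
This quantity has three properties:
\begin{align}
A(\tau)&\geq u(N_\tau-m),\label{A1}\\
\EE\bigl(A(\tau_{m-1})\mid\tau_m\bigr)&=A(\tau_m)-x_m,\label{A2}\\
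\EE\bigl(A(\tau_{m-1})\mid\tau_m\bigr)&\geq\frac1{\mu_m}\sum_{i\in\tau_m}A(\tau_m\setminus i)\geq\frac{m-2}{N_m}A(\tau_m).\label{A3}
\end{align}
For \eqref{A1}, let $b=A(\tau)-\nu/2$, which we may assume is less than $1$. The rows of $B_\tau$ have sums at most $b$, and $\one^TB_\tau\one\leq2b$. So $\mu_\tau-m\leq2b/(1-b)$, that is, $b\geq u(\mu_\tau-m)$, and we finish with $u'\leq1/2$. For \eqref{A2}, the expected loss is $\one^TB_\tau z^\tau/\mu_\tau$, and $B_\tau z^\tau=z^\tau-\one$. For \eqref{A3}, we use $z_i^\tau\geq1$, and the fact that each term of $A$ survives at least $m-2$ of the $m$ removals.

Write $A_m=A(\tau_m)$ and $e_8=N_8-8$. By \eqref{A2}, given $\tau_8$, the variables $A_m$ and $\nu/2+x_1+\dots+x_m$ have the same expectation for $m\leq8$. Since $N_m\leq m+e_8$, repeated use of \eqref{A3} gives
\begin{equation}\label{eight}
\begin{split}
\EE(U'+4\nu\mid\tau_8)&=\EE(1.98A_8+1.27A_7+1.45A_6+1.6A_5+1.7A_4\mid\tau_8)\\
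&\geq K(e_8)A_8.
\end{split}
\end{equation}
By \eqref{A1} and Lemma \ref{budget}, $K(e_8)A_8\geq D(e_8+1)\geq D(p)$. If $k=8$, then $\gamma(X_9)=1=6/7+F(e)$, so $\EE\,M\geq0$.

Suppose that $k=9$, and write $\Delta=\tau_9$. We split the probability $z_i^\Delta/\mu_9$ of removing $i$ first into $1/\mu_9$ and the remainder. By \eqref{step}, the remainder is at least the fraction $1-q^{-1/2}$ of the whole. We apply \eqref{A3} and \eqref{A1} to the first parts, and the bound $D(p)$ to the remainders. As $K(e_8)\geq K(e)$, we get from \eqref{eight} that
\begin{equation}\label{nine}
\EE(U'+4\nu)\geq\frac{7K(e)u(e)}{9+e}+\EE\,(1-q^{-1/2})D(p).
\end{equation}

It remains to estimate the last term of \eqref{pay}. Let $\tau=\Delta\setminus\{i,j\}$. By \eqref{step}, the probability of removing $i$ and then $j$ is $\sqrt{pq}\,\ell_\tau/(\ell_\Delta\mu_8\mu_9)$. Since $N_8N_9\leq1.012\mu_8\mu_9$, this is at most
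\[
1.012\,S\cdot\frac{\ell_\tau}{\ell_\Delta}\cdot\frac{\sqrt7}{56\,(N/7)^{9/2}\sqrt{9+e}}.
\]
The $(i,j)$ entry of $(I-B_\Delta)^{-1}$ is $(\ell_\tau/\ell_\Delta)\,a/\sqrt{1-a^2}$. The entries above the diagonal of this matrix add up to at most $(\mu_9-9)/2\leq e/2$. Therefore
\[
\EE\,\frac\Pi{S+S'}\leq1.012\cdot\frac{133\sqrt7}{112}\cdot\frac{u(e)}{9+e}\leq\frac{3.2\,u(e)}{9+e}.
\]
With \eqref{nine} and Lemma \ref{budget}, this gives $\EE\,M\geq0$.
\end{proof}

\section{The flags of a polygon}\label{s5}

Fix $\tau_1\subset\dots\subset\tau_7$. The flags that begin this way correspond to the half-sides of the polygon $\cW_{\tau_7}$ and to the union of its circular sectors. Their weights are proportional to the rescaled areas $S$. Sectors of total angle $\alpha$ have $S\geq8\alpha$.

We call a polygon {\it standard} if it is the triangle that occurs in $\cP_9$. That is, $N=7$, there are three sides and each has $p=1$, two half-sides have $e=0$, and the other four have $e=\infty$. These half-sides subtend the angles $\alpha_S=\arctan(\sqrt7/3)$ and $\alpha_C=\arctan\sqrt7$, which satisfy $\alpha_S+2\alpha_C=\pi$.

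\begin{theorem}\label{polygon}
Every polygon satisfies $\sum SP\geq0$, with equality only if it is standard.
\end{theorem}

If $N>8$, then $e>1$ and every payment is positive. So we assume that $7\leq N\leq8$.

\subsection{Comparison with angles}
Define the constants
\[
r=\frac{\sqrt7/7}{\alpha_C-\pi/3}=2.3297\ldots,\qquad c=\frac{\pi r}{7.2}=1.0165\ldots.
\]
We count a side with the multiplicity $n(p)=\max(0,\,3.4-p)/2.4$. For a half-side, let
\[
T=S\bigl(F(e)+(1-q^{-1/2})D(p)\bigr)-r\alpha+\frac{\pi r}3\,n(p).
\]

\begin{lemma}\label{half}
At a corner, $T+T'\geq0$, with equality only if $e=0$. For a half-side that ends on the circle, $T\geq0$, with equality only if $N=7$ and $p=1$.
\end{lemma}

\begin{proof}
Hold $p$ and $q$ fixed and vary $N$. By \eqref{S}, $d\alpha/dN\leq S/112$, and $\lambda=d\log S/dN$ lies in $[3/8,9/14]$. On each of the three ranges in the definition of $F$, we have $dF/de+\lambda F>0.05>r/112$. So $T$ is strictly increasing in $N$, and we may take $N=7$. Then $p+q=e+2$, and
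\[
\tan\alpha=\sqrt{\frac{7q}{p(9+e)}},\qquad S=\sigma\tan\alpha,\qquad\sigma=\frac{8p}{7+p}.
\]

Let $\alpha_1$, $S_1=\tan\alpha_1$ and $T_1=S_1F-r(\alpha_1-\pi/3)$ be the values for $p=1$ and the same $e$. We chose $r$ so that $T_1(0)=T_1(\infty)=0$. On $[0,25/11]$,
\[
\frac{dT_1}{de}=\frac{\sqrt7}{(1+e)^{3/2}(9+e)^{1/2}}\Bigl(\frac{12}7+\frac{24(e-1)}{7(9+e)}-\frac{r(1+e)}{2(2+e)}\Bigr).
\]
The bracket increases from a value above $3/4$, and its logarithmic derivative is less than $46/(9+e)^2<3/(2+2e)$. So $T_1$ is concave there. On $[25/11,9/2]$ it decreases, since $F<r\cos^2\alpha_1$. We compute $T_1(2.4)>0.67$ and $T_1(4.5)>0.588$, and so
\begin{equation}\label{T1}
T_1\geq0.279e\quad\text{on }[0,2.4],\qquad T_1>0.588\quad\text{on }[2.4,4.5].
\end{equation}
For $e\geq4.5$ we use $\alpha_C-\alpha_1\geq\sin(\alpha_C-\alpha_1)$ and $\sqrt{1+y}\geq1+2y/(4+y)$ to get
\begin{equation}\label{T1tail}
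\begin{split}
\frac{T_1}{S_1}&\geq F-\frac17+\Bigl(\sqrt{\frac{9+e}{1+e}}-1\Bigr)\Bigl(\frac r8\sqrt{\frac{9+e}{2+e}}-\frac17\Bigr)\\
&\geq\frac2{3(e-1)}+\frac4{e+3}\Bigl(0.148+\frac1{e+4}\Bigr)\geq\frac2{3(e-1)}+\frac{0.59}e.
\end{split}
\end{equation}

For $p\leq3.4$ we have
\begin{equation}\label{diff}
T-T_1=(S-S_1)F+r(\alpha_1-\alpha)+S(1-q^{-1/2})D-c(p-1).
\end{equation}
Here
\begin{equation}\label{ratio}
\frac S{S_1}=\frac8{7+p}\sqrt{1+\frac{(p-1)(q-1)}{e+1}}.
\end{equation}
Also $\sqrt{p(e+1)}+\sqrt q\leq e+2$ by the Cauchy--Schwarz inequality, so
\begin{equation}\label{sine}
\begin{split}
r(\alpha_1-\alpha)\geq r\sin(\alpha_1-\alpha)&=\frac{r(p-1)}{\sqrt{p(e+1)}+\sqrt q}\sqrt{\frac{7(9+e)}{8(7+p)}}\\
&\geq\frac{2.179\,(p-1)}{e+2}\sqrt{\frac{9+e}{8+e}}.
\end{split}
\end{equation}

Suppose first that $e\leq2.4$. By \eqref{ratio},
\[
1-\frac{p-1}{8+e}\leq\frac S{S_1}\leq1+\frac{(p-1)e}{2+2e}.
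\]
If $e\leq1$, the first two terms of \eqref{diff} are at least $-0.07(p-1)$ and $0.72(p-1)$. If $1\leq e\leq2.4$, they are at least $-0.047(p-1)$ and $0.518(p-1)$. Either way, $T\geq T_1-0.546(p-1)$. By \eqref{partner}, $(p-1)+(p'-1)\leq e$, so \eqref{T1} gives $T+T'\geq0.012e$.

Now suppose that $2.4\leq e\leq\infty$. We prove three statements. They imply the lemma, since $q\leq2.1$ forces $p'\leq2.1$, and $T_1>0$ for finite $e$.

(a) {\it If $1<p\leq2.1$, then $T>T_1$.} Here $q\geq e-0.1\geq2.3$, so \eqref{ratio} gives $S\geq S_1>1.444$. By \eqref{diff} and \eqref{sine},
\[
\frac{T-T_1}{p-1}\geq\frac{2.179}{e+2}+1.58\Bigl(1-\frac1{\sqrt{e-0.1}}\Bigr)-c.
\]
The right side increases with $e$, and exceeds $0.01$ at $e=2.4$.

(b) {\it If $p,q\geq2.1$, then $T>0$.} Let $k=\sigma\bigl(F+(1-q^{-1/2})D\bigr)$. Since $\tan\alpha\geq\alpha$,
\[
T\geq(k-r)\alpha+c\max(0,\,3.4-p).
\]
In the present range $F(e)=\min\bigl(\frac13,\frac17+\frac2{3(e-1)}\bigr)$. With this formula for $F$, the quantity $k$ increases with $q$ at fixed $p$, because $D>1.2$. So we may bound it at $q=2.1$. If $p\geq3.4$, then $F\geq1/7+0.64/p$ there, and
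\[
k\geq\frac{8(0.7175p+0.64)}{7+p}>2.36>r.
\]
If $p=3.4-y$ with $0\leq y\leq1.3$, then $k\geq\sigma(1/3+0.3099D)$. Both factors are concave in $p$, and multiplying their chords gives $k\geq2.37-0.945y$. As $\alpha<\arctan\sqrt{7/2.1}<1.07$ and $0.945\cdot1.07<c$, we again get $T>0$.

(c) {\it If $q\leq2.1$, then $T>-T_1$.} Here $p\geq e-0.1\geq2.3$. With $v=\sqrt q$ and $w=\sqrt{7/(p(9+e))}$,
\[
T=\sigma w\bigl(vF+(v-1)D\bigr)-r\arctan(vw)+c\max(0,\,3.4-p).
\]
Since $\sigma(F+D)>2.9>r$, this expression increases with $v$ when the other letters are held fixed. Hence
\begin{equation}\label{low}
T\geq\sigma wF-r\arctan w+c\max(0,\,3.4-p).
\end{equation}
Let $e\leq4.5$, so that $F=1/3$ and $p\leq5.5$. The right side of \eqref{low} decreases with $w$, so we may replace $w$ by $\sqrt{7/(11.4p)}$. The sum of the first two terms is then an increasing function of $p$, with derivative less than $0.4<c$ for $p\leq3.4$. So the minimum is at $p=3.4$, where it exceeds $-0.567$. Now use \eqref{T1}.

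Let $e\geq4.5$. Then $T\geq w(\sigma F-r)$, where $\sigma F\geq\frac87-\frac8{3(7+p)}$. Also $S_1=w\sqrt{p(e+1)}\geq w(e+0.4)$. By \eqref{T1tail},
\[
\frac{T+T_1}w\geq2.399+\frac{1.16}e-\frac{2.67}{6.9+e}-r>2.35-r>0.\qedhere
\]
\end{proof}

The angles at the center add up to $2\pi$, and sectors have $SP\geq16\alpha\geq r\alpha$. Summing Lemma \ref{half} over the polygon, we therefore get
\begin{equation}\label{sum}
\sum SP\geq\sum_{\text{corners}}\Pi+\frac{2\pi r}3\Bigl(3-\sum_{\text{sides}}n(p_i)\Bigr).
\end{equation}
Suppose that $\sum n(p_i)\leq3$. Then $\sum SP\geq0$. Equality forces $N=7$, no sectors, three sides with $p=1$, and half-sides that subtend only $\alpha_S$ or $\alpha_C$. As the six angles add up to $2\pi$, the polygon is then standard. The next lemma deals with the remaining case and completes the proof of Theorem \ref{polygon}.

\subsection{Quadrilaterals}

\begin{lemma}
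If $\sum n(p_i)>3$, then the right side of \eqref{sum} is positive.
\end{lemma}

\begin{proof}
Consider only the sides with $p_i<3.4$, in cyclic order. Let $k\geq4$ be their number and put $\beta=\sum(p_i-1)$, so that $\beta<2.4(k-3)$. They satisfy $c_i^2<0.327$ and $c_i^2\leq\frac18+\frac7{64}(p_i-1)$. By \eqref{angle}, the angle between consecutive normals is at least
\[
\frac\pi2-\arcsin(c_ic_j)\geq\frac\pi2-0.525(c_i^2+c_j^2)>\frac\pi3.
\]
So $k\leq5$. If $k=5$, then $\sum c_i^2<1.15$, and the angles add up to more than $5\pi/2-1.21>2\pi$. Hence $k=4$ and $\beta<2.4$, and we must show that
\begin{equation}\label{goal}
\sum\Pi>2c\,(2.4-\beta).
\end{equation}

Number the sides $1,\dots,4$. The angle between the normals of sides $4$ and $1$ exceeds $\pi/2$ by at most $\arcsin c_1c_2+\arcsin c_2c_3+\arcsin c_3c_4<\pi/2$. Put $\delta=p_1+p_4-2$. By \eqref{angle}, this pair has
\[
a\leq\frac{c_1c_2+c_2c_3+c_3c_4+c_4c_1}{\sqrt{(1-c_1^2)(1-c_4^2)}}\leq\frac{8+\delta/2}7\sum c_i^2.
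\]
By concavity, $(8+\delta/2)(c_1^2+c_4^2)\leq2+\delta$. Also $c_2^2+c_3^2\leq\frac14+\frac7{64}(\beta-\delta)$. Hence
\[
a\leq a_\beta=\frac47+\frac{9\beta}{56}<1.
\]
The same holds for each consecutive pair, so all four pairs form corners.

For fixed $p_i$, $p_j$ and $a$, the quantity $\Pi$ increases with $N\in[7,8]$, because $\frac9{16}>\frac12+\frac1{18}$. At $N=7$, formula \eqref{corner} gives $2+e\leq(2+\beta)/(1-a)$. So each of the four corners has
\[
\Pi\geq\phi(a)=\frac{133\,a(1-a)}{(2+\beta)\sqrt{(1+a)(9-7a+\beta)}}.
\]
On $(0,1)$, the function $\phi$ is log-concave and $\phi(a)/a$ is decreasing. If some corner has $a\geq1/2$, then $\sum\Pi\geq\min(\phi(1/2),\phi(a_\beta))$. Otherwise, \eqref{angle} and $c_i^2\geq1/9$ give $\cos\vartheta\geq(1-8a)/9\geq-1/3$ at each corner. Then
\[
0=\sum\arcsin(\cos\vartheta)\geq\sum\frac{1-8.16a}9,
\]
so $\sum a\geq0.49$ and $\sum\Pi\geq0.98\,\phi(1/2)$. It remains to check that $0.98\,\phi(1/2)$ and $\phi(a_\beta)$ exceed the right side of \eqref{goal}.

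For the first, it is enough that $(2+\beta)(2.4-\beta)\sqrt{5.5+\beta}<13$. The left side is at most $4.84\sqrt7$ for $\beta\leq1.5$, and at most $3.15\sqrt{7.9}$ otherwise. For the second, it is enough that $R_1R_2>1$, where
\[
R_1=\frac{10.51\,a_\beta}{(2+\beta)\sqrt{(1+a_\beta)(5-\beta/8)}},\qquad R_2=\frac{8/3-\beta}{2.4-\beta}.
\]
The function $R_1$ decreases and $R_2$ increases. The following lower bounds finish the proof.
\[
\begin{array}{c|ccccc}
\beta&[0,0.7]&[0.7,1.1]&[1.1,1.4]&[1.4,1.7]&[1.7,2.4)\\ \hline
R_1&0.925&0.869&0.836&0.807&0.753\\
R_2&1.111&1.156&1.205&1.266&1.380
\end{array}\qedhere
\]
\end{proof}

\section{The proof of the main theorem}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
On a wall with $\nu\geq1/20$, every flag has $f>0$. On a wall with $\nu<1/20$, Theorems \ref{simplex} and \ref{polygon} give
\[
\sum\omega f=\sum\omega(f-P)+\sum\omega P\geq0.
\]
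By Lemma \ref{cone}, every integral \eqref{wall} is nonnegative, so $\rho(\cP)\geq\rho$. We saw in Section \ref{s1.2} that $\cP_9$ attains the bound.

Suppose that $\cP$ attains it. Then every wall lies in $Y\geq0$ and has $\nu=0$, there are no flags of length less than $8$, and every polygon is standard. In particular, every sphere belongs to a cluster of eleven mutually tangent spheres. The edges of the walls correspond to the clusters of ten, and the polygons to the clusters of nine.

We claim that any two clusters of ten are joined by a chain in which consecutive clusters share nine spheres. More generally, this holds among the clusters of ten that contain a given cluster of $j$ spheres, by descending induction from $j=9$. For $3\leq j\leq8$, we use that the facets of a compact convex polytope are connected through their common facets. For $j=2$, $1$ and $0$, we use the same fact for the tiles of a tiling. The facets of a wall project to a tiling of $\R^8$, the walls of a cell project to a tiling of its hyperplane, and the cells tile $\cK$.

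All of this applies to $\cP_9$ too. After an isometry, we may assume that $\cP$ and $\cP_9$ share a cluster of eleven. Call a cluster of ten {\it common} if it lies in both packings and has the same edge in both. Those inside the shared cluster are common, since their edges run from the shared vertex through their centers to $Y=0$. A standard triangle is determined by its inscribed circle and any one of its sides, and each side determines its sphere. So a cluster of ten in either packing that shares nine spheres with a common cluster is itself common. By the claim, $\cP=\cP_9$.
\end{proof}

\begin{remark}
The universal cover of a complete hyperbolic $10$-manifold or orbifold $M$ of finite volume with nonempty totally geodesic boundary is the region $\cK$ of a cofinite packing. So
\[
\vol M\geq\frac{128\,\pi^5}{31185\,\zeta(5)}\,\area\partial M.
\]
Equality holds exactly when the universal cover is the region of $\cP_9$. Torsion-free subgroups of finite index in $W$ give manifolds that attain it.
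\end{remark}

\begin{remark}
Suppose a lattice preserves a locally finite family of disjoint hyperplanes in $\HH^{10}$. Each complementary region comes from a cofinite packing, and each hyperplane has two sides. So the family has area at most $1/(2\rho)=0.4127\ldots$ per unit volume. The bound is attained by the superpacking of $\cP_9$ in the sense of \cite{KN19}, which is its orbit under the group generated by the reflections in its own spheres.
\end{remark}

\begin{remark}
The proof uses in an essential way that the holes of $\cP_9$ are regular simplices and cross-polytopes, so that its walls lie in $Y\geq0$. The eight-dimensional packing that Baragar obtains from a nodal Enriques surface has points of $\cK$ arbitrarily far from every hyperplane, in its $E_8$ cusp. We do not know whether it is optimal in its dimension.
\end{remark}

\begin{thebibliography}{JKRT99}

\bibitem[Bar20]{Bar20} A. Baragar, \emph{Enriques surfaces and an Apollonian packing in eight dimensions}, arXiv:2003.09112.

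\bibitem[BB20]{BB20} M. Belolipetsky and M. Bridgeman, \emph{Lower bounds for volumes and orthospectra of hyperbolic manifolds with geodesic boundary}, arXiv:2006.12290.

\bibitem[B\"or78]{Bor78} K. B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar. \textbf{32} (1978), 243--261.

\bibitem[Bow93]{Bow93} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem[BK10]{BK10} M. Bridgeman and J. Kahn, \emph{Hyperbolic volume of $n$-manifolds with geodesic boundary and orthospectra}, arXiv:1002.1905.

\bibitem[Hal12]{Hal12} T. C. Hales, \emph{Dense sphere packings: a blueprint for formal proofs}, London Math. Soc. Lecture Note Ser. 400, Cambridge University Press, 2012.

\bibitem[JKRT99]{JKRT99} N. W. Johnson, R. Kellerhals, J. G. Ratcliffe, and S. T. Tschantz, \emph{The size of a hyperbolic Coxeter simplex}, Transform. Groups \textbf{4} (1999), 329--353.

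\bibitem[KK23]{KK23} M. Kapovich and A. Kontorovich, \emph{On superintegral Kleinian sphere packings, bugs, and arithmetic groups}, J. Reine Angew. Math. \textbf{798} (2023), 105--142.

\bibitem[KN19]{KN19} A. Kontorovich and K. Nakamura, \emph{Geometry and arithmetic of crystallographic sphere packings}, Proc. Natl. Acad. Sci. USA \textbf{116} (2019), 436--441.

\bibitem[Mar11]{Mar11} C. Marchal, \emph{Study of the Kepler's conjecture: the problem of the closest packing}, Math. Z. \textbf{267} (2011), 737--765.

\bibitem[Max82]{Max82} G. Maxwell, \emph{Sphere packings and hyperbolic reflection groups}, J. Algebra \textbf{79} (1982), 78--97.

\bibitem[Miy94]{Miy94} Y. Miyamoto, \emph{Volumes of hyperbolic manifolds with geodesic boundary}, Topology \textbf{33} (1994), 613--629.

\bibitem[Rog58]{Rog58} C. A. Rogers, \emph{The packing of equal spheres}, Proc. London Math. Soc. (3) \textbf{8} (1958), 609--620.

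\bibitem[Via17]{Via17} M. S. Viazovska, \emph{The sphere packing problem in dimension 8}, Ann. of Math. (2) \textbf{185} (2017), 991--1015.

\end{thebibliography}
\end{document}
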